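\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corollary}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\scrM}{\mathscr M}
\newcommand{\scrN}{\mathscr N}
\newcommand{\hh}{\mathsf h}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Scaling limits of lattice gauge theory]{Scaling limits of lattice gauge theory: local algebras and Poincar\'e covariance from corner transfer matrices}
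\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that scaling limits of Wilson's lattice gauge theory are relativistic local quantum field theories as soon as they are translation invariant and obey upper bounds on their correlation functions. This holds in every dimension $d\geq2$, for every compact Lie structure group, with or without Higgs fields, and for arbitrary sequences of bare couplings. We consider composite fields which are scalars for the hypercubic group. If their two-point functions are $o(|x|^{-d-6})$ at short distances, then all $n$-point functions are Euclidean invariant. The exponent is optimal, and it leaves room for the expected singularity of the Yang-Mills action density for $d=3,4$. If the $n$-point functions also obey power bounds, the fields satisfy the Wightman axioms, except possibly uniqueness of the vacuum, and generate a Poincar\'e covariant Haag-Kastler net with wedge duality. The algebra of a wedge is the limit of the time-zero lattice algebras of a half-space, although the fields need not exist at sharp time, and the modular flows of the lattice converge to the Lorentz boosts. For the Kogut-Susskind Hamiltonian we obtain invariance under spatial rotations. The proofs treat Baxter's corner transfer matrices as elements of non-commutative $L^{p}$-spaces. The bounds are hypotheses: we do not prove them for Yang-Mills theory.
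\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec:intro}
The lattice models of Wilson \cite{Wi74} and of Kogut and Susskind \cite{KS75} give a meaning to quantum gauge theory beyond perturbation theory, and they keep gauge invariance and positivity exactly \cite{OSe78}. What they give up is relativity, since a lattice has only finitely many rotations and no light cone. A construction of Yang-Mills theory in the sense of \cite{JW06} therefore has two parts. Correlation functions must be bounded uniformly in the lattice spacing, which is the aim of the program begun by Ba{\l}aban \cite{Ba87}. The resulting limits must then be shown to obey the axioms of relativistic quantum field theory. We refer to \cite{DST26} for the present state of the problem, including a recently announced candidate construction in four dimensions. This article is about the second part.

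Brothier and Stottmeister \cite{BS19} proposed to describe scaling limits of lattice gauge theories by nets of von Neumann algebras. They carried this out for pure Yang-Mills theory in 1+1 dimensions, which has no local observables. Three questions about theories which do have local observables arise from their discussion \cite[Sections 3.4, 4 and 5]{BS19}. Are the lattice symmetries enhanced to continuous ones? Is Einstein causality recovered? Does the description by time-zero algebras survive an infinite field-strength renormalization? Within this approach, free bosons and free fermions have since been treated \cite{MMST21,OSt23}.

The restoration of rotational symmetry is understood in perturbation theory \cite{Sy83} and seen in simulations \cite{LR82}. Constructive proofs, as for the two-dimensional abelian Higgs model \cite{BFS81}, rely on detailed control of the limit, and a compactness argument does not provide such control. For planar random-cluster models, rotational invariance was deduced from the star-triangle relation \cite{DKKMO20}. The work closest to ours is that of Qiu \cite{Qi26}, who obtains rotational invariance of the two-point functions of three-dimensional Ising, Potts and $O(N)$ models. He compares the spectral representations attached to coordinate and diagonal mirrors, and he uses positivity of the correlations.

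Einstein causality for von Neumann algebras is a separate matter, because unbounded fields which commute on a domain need not generate commuting algebras. The usual sufficient conditions are analyticity of the vacuum vector \cite{BZ64} and linear energy bounds \cite{DF77}. Neither is available for general composite fields. With polynomial energy bounds one still needs a supply of bounded local operators, or an additional positivity property \cite{DSW86,BY90}.

We answer the first two questions, and the third for half-spaces, without any analysis of a particular action. For translation-invariant scaling limits of scalar composite fields (definition \ref{def:limit}) we prove the following.
\begin{itemize}
\item[(1)] If the two-point functions are Euclidean invariant, then so are all $n$-point functions. This is the case whenever the two-point functions are $o(|x|^{-d-6})$ at the origin, in particular for scaling dimensions below $d/2+3$ (theorem \ref{th:euclid}). The statement fails with $O$ in place of $o$.
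\item[(2)] If the $n$-point functions obey power bounds of any order, then the fields in opposite coordinate wedges generate commuting von Neumann algebras, and the energy-momentum spectrum is Lorentz invariant (theorem \ref{th:wedge}).
\item[(3)] Under both conditions, the fields generate a Poincar\'e covariant Haag-Kastler net with wedge duality and the Bisognano-Wichmann property. The algebra of a coordinate wedge and its modular flow are the limits of their time-zero lattice counterparts (theorem \ref{th:main}).
\end{itemize}
The Yang-Mills action density is expected to have scaling dimension $d$ for $d=3,4$, which is below the threshold. We do not show that it has a non-trivial scaling limit. We show that, for translation-invariant states, uniform upper bounds suffice to obtain covariance and causality (corollary \ref{cor:wilson}).

Our main tool is Baxter's corner transfer matrix \cite[Chapter 13]{Bx82}. Its relation to Lorentz boosts in integrable models was observed by Thacker \cite{Th86}. We use only that it is a positive operator, which is a form of diagonal reflection positivity \cite{FILS78,KZ23}. Its fractional powers then define ``rotations'' by arbitrary angles on the lattice. These act by conjugation and so respect products, and H\"older's inequality lets us pass from one field to many. The treatment of two-point functions shares the comparison of two families of mirrors with \cite{Qi26}, and it is related to the finite covariance theorem of \cite{BEG67}. That locality forces a Lorentz invariant spectrum goes back to \cite{BB85,Bo92}.

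We proceed in the following order. Section \ref{sec:kin} introduces the models, their scaling limits and the corner transfer matrices. Section \ref{sec:euclid} proves Euclidean invariance. In section \ref{sec:alg}, we construct the net of local algebras. Section \ref{sec:ym} specializes to Yang-Mills theory in the Euclidean and the Hamiltonian formulation, and section \ref{sec:con} lists what remains open.

\section{Lattice gauge theory: Kinematics of scaling limits}
\label{sec:kin}
Throughout, $d\geq2$, points of $\R^{d}$ are written $x=(x_{0},\dots,x_{d-1})=(x_{0},\mathbf x)$, and $B_{d}\subset O(d)$ is the group of signed permutations. Inner products are linear in the second argument.

\subsection{Models and fields}
We allow a general group on the edges, because loop groups will be needed for the Hamiltonian theory.

\begin{definition}
\label{def:model}
Let $G$ be a Polish group with an inversion-invariant probability measure $m$, and let $(\Sigma,\nu)$ be a standard probability space. Let $v\geq0$ be a Borel function on $\Sigma\times G\times\Sigma$ with $v(s,U,s')=v(s',U^{-1},s)$. Let $w\geq0$ be a continuous class function on $G$ such that the kernel $w(UV^{-1})$ is positive semidefinite.

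A configuration on the cube $\Lambda=a\{-L,\dots,L\}^{d}$ assigns $s_{x}\in\Sigma$ to each site and $U_{e}=U_{e^{-1}}^{-1}\in G$ to each oriented edge. The \emph{lattice model} with these data is the probability measure
\begin{align*}
Z^{-1}\prod_{e}v(s_{\partial_{+}e},U_{e},s_{\partial_{-}e})\prod_{p}w(U_{p})\prod_{x}d\nu(s_{x})\prod_{e}dm(U_{e}),
\end{align*}
where $U_{p}$ is the holonomy around the plaquette $p$ and we assume $0<Z<\infty$.
\end{definition}

Wilson's model is the case of a compact group with Haar measure, $v=1$ and $w=\exp(\beta\Re\Tr\pi)$, for $\beta\geq0$ and a finite-dimensional unitary representation $\pi$. Higgs fields are described by $\Sigma$ and $v$. The group $B_{d}$ acts on configurations by moving the cells, and it preserves the measure.

\begin{definition}
\label{def:limit}
Consider a sequence of lattice models with expectations $\E_{N}$ such that $a_{N}\to0$ and $a_{N}L_{N}\to\infty$. All other data may depend on $N$ in any way. A \emph{scalar field} is a family of real random variables $\phi_{N}(x)$, $x\in\Lambda_{N}$, with finite moments such that
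\begin{itemize}
\item[(a)] $\phi_{N}(x)$ depends only on cells within distance $r_{N}$ of $x$, where $r_{N}\to0$;
\item[(b)] $\gamma\phi_{N}(x)=\phi_{N}(\gamma x)$ for $\gamma\in B_{d}$.
\end{itemize}
We put $\phi_{N}(f)=a_{N}^{d}\sum_{x}f(x)\phi_{N}(x)$. A finite family $\{\phi^{\alpha}\}$ of scalar fields has a \emph{scaling limit} if
\begin{align}
\label{eq:limit}
\lim_{N\to\infty}\E_{N}\prod_{i=1}^{n}\phi^{\alpha_{i}}_{N}(f_{i})=\int S^{\alpha_{1}\dots\alpha_{n}}(x^{1},\dots,x^{n})\prod_{i=1}^{n}f_{i}(x^{i})\,dx^{i}
\end{align}
for all $f_{i}\in C^{\infty}_{c}(\R^{d})$ with disjoint supports. Here the Schwinger functions $S^{\alpha_{1}\dots\alpha_{n}}$ are required to be measurable, translation invariant, and bounded on each set $\{\min_{i\neq j}|x^{i}-x^{j}|\geq\delta\}$, $\delta>0$.
\end{definition}

Additive and multiplicative renormalizations are part of $\phi_{N}$. Nothing is assumed at coinciding points, so the variance of $\phi_{N}(f)$ may diverge. We fix a scaling limit from now on. Statements about Schwinger functions are meant almost everywhere, and we often omit the labels $\alpha$. The following two conditions are assumed only where we say so. The first restricts the scaling dimensions:
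\begin{align}
\tag{D}\label{eq:D}
\Gamma^{\alpha}(x)=o(|x|^{-d-6})\ \text{ as }x\to0,\qquad\text{where }S^{\alpha\alpha}(x,y)=\Gamma^{\alpha}(x-y).
\end{align}
The second asks for constants $C$ and $p$, independent of $n$, such that
\begin{align}
\tag{B}\label{eq:B}
|S(x^{1},\dots,x^{n})|\leq\prod_{i=1}^{n}C\delta_{i}^{-p},\qquad\delta_{i}=\min\{1,\min_{j\neq i}|x^{i}-x^{j}|\}.
\end{align}

A \emph{monomial} is a formal commutative product $F=\phi^{\alpha_{1}}(f_{1})\cdots\phi^{\alpha_{n}}(f_{n})$, $n\geq0$, whose test functions have disjoint supports. For an open set $D$, let $\cP(D)$ be the span of the monomials supported in $D$. We write $F_{N}$ for the lattice observable corresponding to $F$, and $S(F)=\lim\E_{N}F_{N}$. Complex conjugation, the translations $\tau_{b}$ and the group $O(d)$ act on monomials through the test functions. The functional $S$ is invariant under translations and under $B_{d}$.

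\subsection{Corner transfer matrices}
\label{sec:ctm}
Put $\zeta(x)=x_{1}+ix_{0}$. Let $R_{\theta}$ be the rotation which multiplies $\zeta$ by $e^{i\theta}$ and fixes the other coordinates, and let $\rho=R_{\pi/2}$. We denote by $\vartheta_{j}$ the change of sign of $x_{j}$, by $\sigma$ the exchange of $x_{0}$ and $x_{1}$, and we set
\begin{align*}
\Theta F=\vartheta_{0}\overline{F},\qquad\R^{d}_{+}=\{x_{0}>0\},\qquad Q=\{x_{0}>0,\ x_{1}>0\}.
\end{align*}

Consider one lattice model. We divide its variables into three kinds:
\begin{itemize}
\item $z$, those on the axis $\{x_{0}=x_{1}=0\}$;
\item $y_{k}$, $k=0,\dots,3$, the remaining ones in $\rho^{k}\{x_{0}=0,\ x_{1}\geq0\}$;
\item $u_{k}$, $k=0,\dots,3$, the remaining ones in $\rho^{k}\overline Q$.
\end{itemize}
By means of $\rho^{k}$, all $y_{k}$ range over the same product probability space $Y$, and we identify the ranges of the $u_{k}$ in the same way. A cell lies in one, two or four of the closed quadrants $\rho^{k}\overline Q$. Accordingly, we give each of these quadrants the weight of the cell, its square root or its fourth root. The density in definition \ref{def:model} then takes the form
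\begin{align*}
\prod_{k\bmod4}W(z;y_{k},y_{k+1};u_{k}),
\end{align*}
where $W$ includes a factor $Z^{-1/4}$. For a function $F$ of the variables in $\overline Q$ and a function $F'$ of the variables in $\overline{\R^{d}_{+}}$, both with finite moments, define the kernels
\begin{align*}
\wh F(z;y_{0},y_{1})&=\int F\,W(z;y_{0},y_{1};u_{0})\,du_{0},\\
\hh(F')(z;y_{0},y_{2})&=\int F'\,W(z;y_{0},y_{1};u_{0})W(z;y_{1},y_{2};u_{1})\,du_{0}\,dy_{1}\,du_{1}.
\end{align*}
We regard them as $z$-dependent operators on $L^{2}(Y)$. They are affiliated with the von Neumann algebra
\begin{align*}
\scrN_{N}=L^{\infty}(dz)\,\overline\otimes\,B(L^{2}(Y)),\qquad\tr=\int dz\,\Tr.
\end{align*}
We write $\|X\|_{q}=(\tr|X|^{q})^{1/q}$ and $L^{q}=L^{q}(\scrN_{N},\tr)$. The operator $\wh1$ is the corner transfer matrix.

\begin{prop}
\label{prop:ctm}
Let $F,F_{k},K$ be functions on the quadrant and $F',K'$ functions on the half-space as above.
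\begin{itemize}
\item[(a)] $\wh F\in L^{4}$, $\wh F^{*}=\wh{\sigma\overline F}$, and $\E\prod_{k=0}^{3}\rho^{k}F_{k}=\tr(\wh F_{0}\wh F_{1}\wh F_{2}\wh F_{3})$.
\item[(b)] $\hh(F')\in L^{2}$, $\hh(F')^{*}=\hh(\vartheta_{1}\overline{F'})$, $\hh(F\cdot\rho K)=\wh F\wh K$, and $\E(\Theta F'\cdot K')=\tr(\hh(F')^{*}\hh(K'))$.
\item[(c)] $\wh1\geq0$, and the measure is reflection positive with respect to $\sigma$.
\end{itemize}
\end{prop}
\begin{proof}
On $\{x_{0}=0\}$ we have $\sigma=\rho$ and $\vartheta_{1}=\rho^{2}$. Hence the formulas in (a) and (b) hold for kernels by symmetry and Fubini's theorem. Applying (a) to $|F|$ and its mirror images shows that the kernel of $\wh{|F|}{}^{*}\wh{|F|}$ is square integrable. Thus the kernels define operators in $L^{4}$, and (b) similarly gives $\hh(F')\in L^{2}$.

For (c), note that the hyperplane $x_{0}=x_{1}$ cuts no edge. The only plaquettes it cuts are parallel to the $(0,1)$-plane and have two opposite corners on the hyperplane. Such a plaquette has weight $w(U_{+}U_{-}^{-1})$, where $U_{\pm}$ are the holonomies of the two boundary paths joining these corners, and $\sigma$ exchanges the two paths. Fix the variables on the hyperplane, and use $\sigma$ to identify the variables $c_{+}$ and $c_{-}$ on its two sides. Both quadratic forms in (c) are then integrals, with a non-negative weight, of expressions
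\begin{align*}
\iint\overline{g(c_{-})}\,k(c_{-},c_{+})\,g(c_{+})\,dc_{-}dc_{+},
\end{align*}
where $k$ is the product of the weights of the cut plaquettes. By Schur's product theorem, $k$ is positive semidefinite.
\end{proof}

\begin{remark}
\label{rem:timezero}
The space $L^{2}(\scrN_{N},\tr)$ consists of the wave functions of the time-zero configuration $(z,y_{0},y_{2})$. For Wilson's model it is the Hilbert space of Hamiltonian lattice gauge theory used in \cite{BS19}. Acting by left multiplication, $\scrN_{N}$ is the time-zero field algebra of the half-space $x_{1}>0$, together with the multiplication operators on its boundary. The vector $\hh(1)=\wh1^{2}$ induces on it the density matrix $\wh1^{4}$.
\end{remark}

\subsection{Hilbert spaces and the light cone}
We call the vectors $\pm e_{j}$ and $(\pm e_{i}\pm e_{j})/\sqrt2$, $i\neq j$, \emph{mirror normals}. For such a vector $n$, let $\Theta_{n}$ be the reflection in $n^{\perp}$ composed with complex conjugation. By proposition \ref{prop:ctm}, the form $S(\Theta_{n}F\cdot K)$ is positive semidefinite on $\cP(\{x\cdot n>0\})$. We denote the resulting Hilbert space by $\cH_{n}$ and the class of $F$ by $[F]$. Since $S(\Theta_{n}F\cdot\tau_{b}F)$ is bounded and continuous for $b\cdot n\geq0$, the usual construction \cite{OS73} gives commuting self-adjoint operators $H_{n}\geq0$ and $P_{n}$ with
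\begin{align*}
[\tau_{b}F]=T_{n}(b)[F],\qquad T_{n}(b)=e^{-(b\cdot n)H_{n}+ib^{\perp}\cdot P_{n}},\qquad b\cdot n\geq0.
\end{align*}
For $n=e_{0}$ we drop the index and write $\Omega=[1]$. We need a simple case of the flat tube theorem, cf.~\cite{OS75}.

\begin{lemma}
\label{lem:cross}
Let $g$ be continuous on $\R^{2}$. Suppose that, whenever one variable is real, $g$ extends holomorphically in the other to the strip $|\Im\cdot|<\pi/2$, with modulus at most $C$. Then $g$ extends holomorphically to $|\Im s|+|\Im s'|<\pi/2$, with modulus at most $C$.
\end{lemma}
\begin{proof}
Shifting one contour at a time shows that the Fourier transform of $g(s,s')e^{-s^{2}-s'^{2}}$ is $O(e^{-c\max(|k|,|k'|)})$ for every $c<\pi/2$. Fourier inversion gives the extension. The same argument applies to $1/(g-\lambda)$ for $|\lambda|>C$, so the extension omits every such value $\lambda$.
\end{proof}

\begin{prop}
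\label{prop:cone}
If $n,n'$ are orthogonal mirror normals in the $(0,1)$-plane, then $|n'\cdot P_{n}|\leq H_{n}$. In particular, $|P_{j}|\leq H$ for $j=1,\dots,d-1$.
\end{prop}
\begin{proof}
The vectors $n_{\pm}=(n\pm n')/\sqrt2$ are again mirror normals. For $F\in\cP(\{x\cdot n>0\})$ put
\begin{align*}
k(b)=S(\Theta_{n}F\cdot\tau_{b}F),\qquad b=u_{+}n_{+}+u_{-}n_{-}=tn+yn'.
\end{align*}
Choose $u>0$ so large that, for each sign, a hyperplane orthogonal to $n_{\pm}$ separates $\Theta_{n}F$ from $\tau_{un_{\pm}}F$. For $u_{+}\geq u$, the function $k$ is then a matrix element of $T_{n_{+}}((u_{+}-u)n_{+}+u_{-}n_{-})$ between two fixed vectors. It is therefore holomorphic in $\Re u_{+}>u$ and bounded uniformly in $u_{-}\in\R$. The same holds with the signs exchanged.

We apply lemma \ref{lem:cross} in the variables $\log(u_{\pm}-u)$. With $t_{0}=\sqrt2u$ and $t>t_{0}$, the condition $|\arg(t-t_{0}+y)|+|\arg(t-t_{0}-y)|<\pi/2$ describes the disc $|y|<t-t_{0}$. So $k$ is holomorphic in $y$ on this disc, with a bound $C$ independent of $t$.

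For real $y$ we have $k=\int e^{-tE+iyp}d\mu(E,p)$, where $\mu$ is the spectral measure of $(H_{n},n'\cdot P_{n})$ in $[F]$. A finite positive measure whose Fourier transform extends holomorphically to a disc about $0$ has exponential moments up to the radius of the disc, and they are given by the extension \cite[Section 7.1]{Lu70}. Hence $\int e^{-t(E\pm\lambda p)}d\mu\leq C$ for $0<\lambda<1$ and all large $t$. Letting $t\to\infty$ and then $\lambda\to1$ shows that $\mu$ is supported in $E\geq|p|$. The last claim follows by permuting coordinates.
\end{proof}

\begin{corollary}
\label{cor:dense}
For a monomial $F$, the map $b\mapsto[\tau_{b}F]$ is real analytic on the open convex set where $\tau_{b}F\in\cP(\R^{d}_{+})$. If $D\subset\R^{d}_{+}$ is a translate of $Q$ or of $\rho Q$, then $[\cP(D)]$ is dense in $\cH$.
\end{corollary}
\begin{proof}
By proposition \ref{prop:cone}, $T(b)$ is holomorphic for $\Re b_{0}>\sum_{j\geq1}|\Im b_{j}|$. A vector orthogonal to $[\cP(D)]$ is orthogonal to $[\tau_{b}F]$ for $b$ in an open set. If $F\in\cP(\R^{d}_{+})$, it is therefore orthogonal to $[F]$.
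\end{proof}

\subsection{Sequences of corner transfer matrices}
\label{sec:seq}
We fix a free ultrafilter on the integers and take limits of bounded sequences along it. It is convenient to make the corner transfer matrix injective, so we choose positive injective operators $A_{N}\in L^{4}$ with $\|A_{N}-\wh1_{N}\|_{4}\to0$.

\begin{definition}
A sequence $X=(X_{N})$ has \emph{angle} $\kappa>0$ if $X_{N}\in L^{4/\kappa}(\scrN_{N},\tr)$ with bounded norms. We put $\|X\|=\lim\|X_{N}\|_{4/\kappa}$, and we write $X\approx X'$ if $\|X-X'\|=0$.
\end{definition}

Angles are thus measured in quadrants. H\"older's inequality holds for all exponents in $(0,\infty]$ \cite{FK86}. It says that angles add under multiplication and that $\|XX'\|\leq\|X\|\|X'\|$. We also have $\|X^{*}\|=\|X\|$ and $\|XX^{*}\|=\|X\|^{2}$. The sequence $A^{\kappa}$ has angle $\kappa$ and norm one. For $F\in\cP(Q)$, the sequence $\wh F=(\wh{F_{N}})$ is defined for large $N$. It has angle one, because by proposition \ref{prop:ctm}(a) the number $\|\wh{F_{N}}\|_{4}^{4}$ is an expectation of fields with disjoint supports.

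The sequences of angle two, modulo $\approx$, form the ultraproduct Hilbert space $\cK$. By proposition \ref{prop:ctm}(b), the map $[F]\mapsto(\hh(F_{N}))$ is an isometry. We use it to regard $\cH$ as a closed subspace of $\cK$. Then
\begin{align}
\label{eq:dictionary}
\Omega\approx A^{2},\qquad[F]\approx\wh FA,\qquad[\rho K]\approx A\wh K,\qquad[F\cdot\rho K]\approx\wh F\wh K
\end{align}
for $F,K\in\cP(Q)$. The inverses of the $A_{N}$ obey no uniform bound. The next lemma nevertheless allows us to cancel a factor $A$.

\begin{lemma}
\label{lem:cancel}
Let $X$ be a sequence of any angle and $F\in\cP(Q)$. If $XA\approx0$, then $X\wh F\approx0$. If $AX\approx0$, then $\wh FX\approx0$.
\end{lemma}
\begin{proof}
The vector $\wh F\wh F^{*}\approx[F\cdot\rho\sigma\overline F]$ belongs to $\cH$. By corollary \ref{cor:dense}, for every $\varepsilon>0$ there is $K\in\cP(Q)$ with $\|\wh F\wh F^{*}-A\wh K\|<\varepsilon$. Since $XA\wh K\approx0$ and $\varepsilon$ is arbitrary, $X\wh F\wh F^{*}\approx0$. Hence $\|X\wh F\|^{2}=\|X\wh F\wh F^{*}X^{*}\|=0$. The second statement follows by taking adjoints.
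\end{proof}

\section{Euclidean invariance}
\label{sec:euclid}

\subsection{Two-point functions}

\begin{prop}
\label{prop:two}
If $\Gamma(x)=o(|x|^{-d-6})$ as $x\to0$, then $\Gamma\circ R_{\theta}=\Gamma$ for all $\theta$.
\end{prop}
\begin{proof}
Let $\chi_{j}\geq0$ be radial test functions of integral one whose supports shrink to the origin. For a mirror normal $n$ and $\varepsilon>0$, the vectors $[\tau_{\varepsilon n}\phi(\chi_{j})]\in\cH_{n}$ are bounded. Let $\xi_{\varepsilon}$ be their weak limit. Then $[\phi(f)]=\int f(x)T_{n}(x-\varepsilon n)\xi_{\varepsilon}dx$ if $f$ is supported in $x\cdot n>\varepsilon$. Hence $\Gamma(x)=\langle\xi_{\varepsilon},T_{n}(x-2\varepsilon n)\xi_{\varepsilon}\rangle$ for $x\cdot n>2\varepsilon$. So $\Gamma$ is continuous away from the origin, and
\begin{align}
\label{eq:laplace}
\Gamma(x)=\int e^{-(x\cdot n)E+ix^{\perp}\cdot p}\,d\mu_{n}(E,p),\qquad x\cdot n>0.
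\end{align}
The positive measure $\mu_{n}$ is $e^{2\varepsilon E}$ times the spectral measure of $\xi_{\varepsilon}$. It does not depend on $\varepsilon$, by uniqueness of Laplace transforms.

For $q\in\R^{d-2}$ put
\begin{align*}
g(x_{0},x_{1})=\int_{\R^{d-2}}\Gamma(x_{0},x_{1},y)\,e^{-|y|^{2}}\cos(q\cdot y)\,dy,
\end{align*}
with $g=\Gamma$ if $d=2$. As $\Gamma$ is even in $y$, it suffices to show that each $g$ is radial. For every $\varepsilon>0$ we have $|\Gamma(x)|\leq\varepsilon|x|^{-d-6}+C_{\varepsilon}$, and therefore $g(r,0)=o(r^{-8})$ as $r\to0$. The function $e^{-|y|^{2}}\cos(q\cdot y)$ has a positive Fourier transform. Thus \eqref{eq:laplace} and proposition \ref{prop:cone} give, for $n,n'$ as in that proposition,
\begin{align}
\label{eq:planar}
g(tn+un')=\int_{E\geq|p|}e^{-tE+iup}\,d\mu'_{n}(E,p),\qquad t>0,
\end{align}
with a positive measure $\mu'_{n}$.

Fix $r>0$ and let $\gamma(\theta)=g(r\cos\theta,r\sin\theta)$. This function is real, even and $\pi/2$-periodic. For $\theta=s+i\chi$ with $|s|<\pi/2$, and for $E\geq|p|$,
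\begin{align*}
\Re(-E\cos\theta+ip\sin\theta)=-\cos s\,(E\cosh\chi+p\sinh\chi)\leq-Ee^{-|\chi|}\cos s.
\end{align*}
So \eqref{eq:planar} with $n=e_{0}$ extends $\gamma$ holomorphically to $|\Re\theta|<\pi/2$, and periodicity extends it to an entire function. For $|s|\leq\pi/4$ we get
\begin{align*}
|\gamma(s+i\chi)|\leq g(re^{-|\chi|}/\sqrt2,0)=o(e^{8|\chi|}),\qquad|\chi|\to\infty.
\end{align*}
The Fourier coefficients of $e^{4ik\theta}$ with $|k|\geq2$ therefore vanish, and $\gamma(\theta)=c_{0}+c_{1}\cos4\theta$.

For imaginary angles the integrand in \eqref{eq:planar} is positive. Taking $n=e_{0}$ gives $c_{0}+c_{1}\cosh4\chi=\gamma(i\chi)\geq0$. Taking $n=(e_{0}+e_{1})/\sqrt2$ gives $c_{0}-c_{1}\cosh4\chi=\gamma(\pi/4+i\chi)\geq0$. Both hold for all $\chi$, so $c_{1}=0$.
\end{proof}

\subsection{From two points to $n$ points}
By \eqref{eq:dictionary}, we have $A[F]\approx[\rho F]A$ for $F\in\cP(Q)$. We want the same relation for small angles:
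\begin{align}
\label{eq:rot}
A^{\kappa}[F]\approx[R_{\theta}F]A^{\kappa},\qquad\kappa=2\theta/\pi.
\end{align}

\begin{definition}
A monomial $F$ is \emph{regular} if there is $\theta_{0}\in(0,\pi/2]$ with the following property. For $0<\theta<\theta_{0}$, the relation \eqref{eq:rot} holds for every translate $\tau_{b}F$ such that $\tau_{b}F$ and $R_{\theta}\tau_{b}F$ are supported in $\R^{d}_{+}$.
\end{definition}

\begin{lemma}
\label{lem:open}
For fixed $\theta$, it suffices to verify \eqref{eq:rot} for $\tau_{b}F$ with $b$ in a non-empty open subset of the admissible translations.
\end{lemma}
\begin{proof}
By H\"older's inequality, the pairs $(\xi,\eta)$ with $A^{\kappa}\xi\approx\eta A^{\kappa}$ form a closed subspace of $\cH\oplus\cH$. The admissible $b$ form an open convex set, on which $([\tau_{b}F],[\tau_{R_{\theta}b}R_{\theta}F])$ is real analytic by corollary \ref{cor:dense}.
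\end{proof}

\begin{lemma}
\label{lem:one}
If $\Gamma^{\alpha}$ is invariant under all $R_{\theta}$, then every $\phi^{\alpha}(f)$ is regular.
\end{lemma}
\begin{proof}
By lemma \ref{lem:open}, it is enough to prove \eqref{eq:rot} for $0<\theta<\pi/2$ and all $f$ supported in the sector $0<\arg\zeta<\pi/4$. For some $\varepsilon>0$, the vectors $\xi(s)=[\phi(R_{s}f)]$ are defined for $s\in I=(-\varepsilon,3\pi/4)$. Since $\vartheta_{0}R_{s}=R_{-s}\vartheta_{0}$, the hypothesis gives $\langle\xi(s),\xi(s')\rangle=c(s+s')$ with a continuous function $c$. By Widder's theorem \cite{Wd34}, positivity of this kernel implies that $c(s)=\int e^{sk}d\mu(k)$ on $I+I$ for a positive measure $\mu$ on $\R$. The functions
\begin{align}
\label{eq:total}
e^{sk}(1+e^{\pi k/2}),\qquad-\varepsilon<s<\pi/4,
\end{align}
are total in $L^{2}(\mu)$, by uniqueness of Laplace transforms. Thus $\xi(s)\mapsto e^{sk}$ identifies the closed span of the $\xi(s)$ with $L^{2}(\mu)$.

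Let $\ell_{N}$ and $\ell'_{N}$ be left and right multiplication by $A_{N}$ on $L^{2}(\scrN_{N},\tr)$. They are positive, injective and commute strongly. Put $D_{N}=\ell'_{N}/(\ell_{N}+\ell'_{N})$, so that $0\leq D_{N}\leq1$. Comparing matrix elements in an eigenbasis of $A_{N}(z)$, we find for $X\in L^{4}$ and $0<\kappa<1$
\begin{align}
\label{eq:D1}
D_{N}(XA_{N}+A_{N}X)&=XA_{N},\\
\label{eq:D2}
D_{N}^{1-\kappa}(1-D_{N})^{\kappa}(XA_{N}+A_{N}X)&=A_{N}^{\kappa}XA_{N}^{1-\kappa}.
\end{align}
The sequence $(D_{N})$ defines a positive contraction $D$ on $\cK$. By polynomial approximation, continuous functions of $D$ may be computed term by term.

Take $X=\wh{\phi(R_{s}f)}$ with $-\varepsilon<s<\pi/4$ in \eqref{eq:D1}. By \eqref{eq:dictionary}, we obtain
\begin{align*}
D\big(\xi(s)+\xi(s+\pi/2)\big)=\xi(s).
\end{align*}
Since the functions \eqref{eq:total} are total, $D$ leaves $L^{2}(\mu)$ invariant and acts there by multiplication with $(1+e^{\pi k/2})^{-1}$. Hence $D^{1-\kappa}(1-D)^{\kappa}$ acts by multiplication with $e^{\theta k}(1+e^{\pi k/2})^{-1}$, and it maps $\xi(0)+\xi(\pi/2)$ to $\xi(\theta)$. By \eqref{eq:D2}, this means $A^{\kappa}\wh{\phi(f)}A^{1-\kappa}\approx\xi(\theta)$. Multiplying by $A^{\kappa}$ from the right gives \eqref{eq:rot}.
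\end{proof}

\begin{lemma}
\label{lem:product}
If a hyperplane $x_{1}=\textup{const.}$ separates the supports of two regular monomials, then their product is regular.
\end{lemma}
\begin{proof}
For $b$ in a small ball and all sufficiently small $\theta$, the translate of the product by $b$ has the form $F_{0}\cdot\rho K_{0}$, where $F_{0}$, $K_{0}$, $F_{1}=R_{\theta}F_{0}$ and $K_{1}=R_{\theta}K_{0}$ are all supported in $Q$. Put
\begin{align*}
X=A^{\kappa}\wh F_{0}-\wh F_{1}A^{\kappa},\qquad X'=A^{\kappa}\wh K_{0}-\wh K_{1}A^{\kappa}.
\end{align*}
By \eqref{eq:dictionary}, regularity of the two factors says that $XA\approx0$ and $AX'\approx0$. Lemma \ref{lem:cancel} now gives
\begin{align*}
A^{\kappa}\wh F_{0}\wh K_{0}-\wh F_{1}\wh K_{1}A^{\kappa}=X\wh K_{0}+\wh F_{1}X'\approx0.
\end{align*}
This is \eqref{eq:rot} for $F_{0}\cdot\rho K_{0}$, and lemma \ref{lem:open} completes the proof.
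\end{proof}

\begin{theo}
\label{th:euclid}
If the two-point functions $\Gamma^{\alpha}$ of a scaling limit are invariant under the rotations $R_{\theta}$, then all its Schwinger functions are invariant under $O(d)$. In particular, every scaling limit satisfying \eqref{eq:D} is Euclidean invariant.
\end{theo}
\begin{proof}
Let $F$ be a monomial whose test functions are supported in disjoint slabs $\{x_{1}\in I_{i}\}$, with compact intervals $I_{i}$. By lemmas \ref{lem:one} and \ref{lem:product} and induction, $F$ is regular. Translate it into $\R^{d}_{+}$, multiply \eqref{eq:rot} by $A^{2-\kappa}$ from the left, and take the trace. By cyclicity of the trace, $\langle\Omega,[F]\rangle=\langle\Omega,[R_{\theta}F]\rangle$. Thus $S(F)=S(R_{\theta}F)$ for small $\theta>0$.

Let $\mathcal L$ be the vector field generating the simultaneous rotation $R_{\theta}$ of $n$ points, and let $S_{n}$ be an $n$-point function. We have shown that the distribution $\mathcal LS_{n}$ vanishes where the coordinates $x_{1}^{i}$ are pairwise distinct. By $\rho$-invariance, it also vanishes where the $x_{0}^{i}$ are pairwise distinct. Its support is therefore contained in a finite union $V$ of linear subspaces of codimension two.

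Let $f$ be a test function supported at non-coinciding points. Let $\eta_{\varepsilon}$ be a cutoff function which equals one near $V$, is supported within distance $\varepsilon$ of $V$, and has gradient $O(1/\varepsilon)$. Since $S_{n}$ is bounded on $\supp f$,
\begin{align*}
\int S_{n}\,\mathcal Lf=\int S_{n}\,\mathcal L(\eta_{\varepsilon}f)=O(\varepsilon^{-1}\cdot\varepsilon^{2}).
\end{align*}
Hence $\mathcal LS_{n}=0$, and $S_{n}$ is invariant under all $R_{\theta}$. These rotations and $B_{d}$ generate $O(d)$. The last assertion follows from proposition \ref{prop:two}.
\end{proof}

\begin{remark}[Optimality]
\label{rem:sharp}
Let $G$ be trivial and let $s$ be the lattice free field of unit mass. Put $\phi_{N}=\sum_{j}(\nabla_{j}^{*}\nabla_{j})^{2}s$, with difference quotients $\nabla_{j}$. This is a scalar field. If the cubes grow fast enough, it has a Gaussian scaling limit with
\begin{align*}
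\Gamma=\Big(\sum_{j}\partial_{j}^{4}\Big)^{2}(1-\Delta)^{-1}\delta_{0}=O(|x|^{-d-6}).
\end{align*}
Suppose $\Gamma$ were rotation invariant away from the origin. Then the angular derivative of $(\sum_{j}p_{j}^{4})^{2}$ would be divisible by $1+\sum_{j}p_{j}^{2}$. Evaluation at $p=i(\cos\theta,\sin\theta,0,\dots,0)$ shows that this is false. Thus $o$ cannot be replaced by $O$ in \eqref{eq:D}, in any dimension.
\end{remark}

\section{The local von Neumann algebras}
\label{sec:alg}
In this section we assume \eqref{eq:B}, with $p$ a positive integer. Condition \eqref{eq:D} is not needed before section \ref{sec:poincare}.

\subsection{Fields in real time}
\label{sec:real}
Let $\cD=\bigcap_{k}D(H^{k})$ with its Fr\'echet topology.

\begin{prop}
\label{prop:energy}
For each field there is a hermitian form $\phi(0)$ on $\cD$ such that $(1+H)^{-p-1}\phi(0)(1+H)^{-p-1}$ is bounded and
\begin{align}
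\label{eq:insert}
[\phi(f)F]=\int f(x)\,T(x)\phi(0)T(x)^{-1}[F]\,dx
\end{align}
whenever $\supp f\subset\{0<x_{0}<t\}$ and $F\in\cP(\{x_{0}>t\})$.
\end{prop}
\begin{proof}
Take $0<\varepsilon\leq1$ and mollifiers $\chi_{j}$ as in proposition \ref{prop:two}, supported in $|x|<\varepsilon/2$. Put
\begin{align*}
X_{\varepsilon,j}[F]=[\tau_{\varepsilon e_{0}}\phi(\chi_{j})\cdot\tau_{2\varepsilon e_{0}}F].
\end{align*}
By translation invariance this prescription is symmetric, and hence well defined, on $[\cP(\R^{d}_{+})]$. The quantity $\|X_{\varepsilon,j}^{n}[F]\|^{2}$ involves a chain of $2n$ points with $\delta_{i}\geq\varepsilon/2$. It also involves a fixed number of further points, whose $\delta_{i}$ are bounded below independently of $n$. By \eqref{eq:B}, it is at most $C_{F,\varepsilon}(C(2/\varepsilon)^{p})^{2n}$. For a symmetric operator, the Cauchy-Schwarz inequality gives $\|X\xi\|\leq\|\xi\|^{1-1/n}\|X^{n}\xi\|^{1/n}$ when $n$ is a power of two. Therefore $\|X_{\varepsilon,j}\|\leq C(2/\varepsilon)^{p}$.

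Let $X_{\varepsilon}$ be the weak limit of $X_{\varepsilon,j}$ along the ultrafilter. Since $X_{\varepsilon+s}=e^{-sH}X_{\varepsilon}e^{-sH}$, there is a single form $\phi(0)$ with $X_{\varepsilon}=e^{-\varepsilon H}\phi(0)e^{-\varepsilon H}$, and
\begin{align*}
\|e^{-sH}\phi(0)e^{-s'H}\|\leq C'\min(s,s',1)^{-p}.
\end{align*}
Integration against $(ss')^{p}e^{-s-s'}$ gives the energy bound. For small $\varepsilon$ we have
\begin{align*}
[\phi(f*\chi_{j})F]=\int f(x)\,T(x-\varepsilon e_{0})X_{\varepsilon,j}[\tau_{-x-\varepsilon e_{0}}F]\,dx.
\end{align*}
The matrix elements of the integrand are equicontinuous in $x$, so the limit in $j$ gives \eqref{eq:insert}.
\end{proof}

On Minkowski space we put
\begin{align*}
U(x)=e^{ix_{0}H+i\mathbf x\cdot P},\qquad\Phi(f)=\int f(x)\,U(x)\phi(0)U(x)^{*}dx.
\end{align*}
The relation $[H,\Phi(f)]=i\Phi(\partial_{0}f)$ allows us to move powers of $1+H$ across $\Phi(f)$. As in \cite{FH81}, it follows that $\Phi(f)$ is a continuous operator on $\cD$, tempered in $f$, with $\Phi(\overline f)\subset\Phi(f)^{*}$.

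Iterating \eqref{eq:insert}, we see that the vectors of monomials with time-ordered supports arise by smearing
\begin{align}
\label{eq:psi}
\Psi(x^{1},\dots,x^{n})=T(x^{1})\phi(0)T(x^{2}-x^{1})\phi(0)\cdots T(x^{n}-x^{n-1})\phi(0)\Omega.
\end{align}
These vectors are total in $\cH$, because the Schwinger functions are locally bounded and configurations with coinciding times form a null set. The function $\Psi$ is holomorphic in $x^{1}_{0}$ and the time differences when they have positive real part. Its boundary value is the distribution $\Phi(x^{1})\cdots\Phi(x^{n})\Omega$. Consequently, the space $\cD_{0}$ obtained by applying polynomials in the $\Phi^{\alpha}(f)$ to $\Omega$ is dense in $\cH$. Being invariant under $e^{itH}$, it is dense in $\cD$, and so it is a core for each $\Phi^{\alpha}(f)$.

\begin{definition}
\label{def:net}
For an open subset $\cO$ of Minkowski space, $\scrM(\cO)$ is the smallest von Neumann algebra on $\cH$ with which the closures of all $\Phi^{\alpha}(f)$, $f\in C^{\infty}_{c}(\cO)$, are affiliated.
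\end{definition}

Thus $B\in\scrM(\cO)'$ if and only if $B\overline{\Phi(f)}\subset\overline{\Phi(f)}B$ for all these fields, and likewise for $B^{*}$. The net $\scrM$ is isotonous and translation covariant.

The vector $\Omega$ is cyclic for $\scrM(\cO)$ whenever $\cO\neq\emptyset$. Indeed, the projection onto $\overline{\scrM(\cO)\Omega}$ commutes with the fields in $\cO$, so its range contains all polynomials in these fields applied to $\Omega$. These vectors are dense by the Reeh-Schlieder argument \cite{SW64}, which needs only that the spectrum of $U$ lies in a pointed convex cone. Proposition \ref{prop:cone} provides such a cone.

\subsection{Time-zero algebras of half-spaces}
Bounded sequences $b_{N}\in\scrN_{N}$ act on $\cK$ by left multiplication. Let $\scrN$ be the von Neumann algebra they generate, and let $J$ be the conjugation $(X_{N})\mapsto(X_{N}^{*})$ of $\cK$. We use Raynaud's theorem that an ultraproduct of standard forms is a standard form \cite[Section 1]{Ra02}, see also \cite[Section 3]{AH14}. In our situation it states that
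\begin{align}
\label{eq:raynaud}
\scrN'=J\scrN J.
\end{align}
Let $\Pi$ be the projection of $\cK$ onto $\cH$. We regard $\Pi\scrN\Pi$ and $\Pi\scrN'\Pi$ as sets of operators on $\cH$. The right and left wedges are $W_{\mathrm R}=\{x_{1}>|x_{0}|\}$ and $W_{\mathrm L}=\{x_{1}<-|x_{0}|\}$.

By proposition \ref{prop:ctm}(b), we have $J[F]=[\vartheta_{1}\overline F]$. Hence $J$ commutes with $\Pi$, $H$ and $\phi(0)$, and it implements the reflection $\vartheta_{0}\vartheta_{1}$ on the fields $\Phi$. In particular, $J\scrM(W_{\mathrm L})J=\scrM(W_{\mathrm R})$.

\begin{lemma}
\label{lem:glue}
$\Pi\scrN\Pi\subset\scrM(W_{\mathrm L})'$ and $\Pi\scrN'\Pi\subset\scrM(W_{\mathrm R})'$.
\end{lemma}
\begin{proof}
By \eqref{eq:raynaud}, the second inclusion follows from the first. For the first, it suffices to treat $B=\Pi b\Pi$ with a bounded sequence $b$. The idea is to compute the matrix elements of $B$ with $-x_{1}$ in the role of time.

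Let $F=\rho F'$ and $K=\rho K'$ with $F',K'\in\cP(Q)$. By \eqref{eq:dictionary} and cyclicity of the trace,
\begin{align*}
\langle[F],B[K]\rangle=\lim\tr\big(\wh{F'}{}^{*}AbA\wh{K'}\big)=\big\langle Ab^{*}A,\ \wh{K'}\wh{F'}{}^{*}\big\rangle.
\end{align*}
We have $\wh{K'}\wh{F'}{}^{*}\approx[K'\cdot\rho\sigma\overline{F'}]$ and $\rho\sigma\rho^{-1}=\rho^{-1}\vartheta_{0}$. With $\eta=\Pi(Ab^{*}A)\in\cH$, this gives
\begin{align}
\label{eq:sideways}
\langle[F],B[K]\rangle=\langle\eta,[\rho^{-1}(\Theta F\cdot K)]\rangle,\qquad F,K\in\cP(\rho Q).
\end{align}

Now fix $r>0$ and $F,K\in\cP(\{x_{0}>1,\ x_{1}<-2r\})$. Then $[F]$ and $[K]$ lie in the range of $e^{-H}$, and $\Xi=[\rho^{-1}(\Theta F\cdot K)]$ lies in the range of $e^{-2rH}$. Abbreviate $\phi\{x\}=T(x)\phi(0)T(x)^{-1}$. For $\mathbf y=(-u,y')$ with $0<u<r$ and $y'\in\R^{d-2}$, consider
\begin{align*}
c_{+}(t,\mathbf y)&=\langle[F],B\,\phi\{t,\mathbf y\}[K]\rangle,&0&<\Re t<1,\\
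c_{-}(t,\mathbf y)&=\langle\phi\{-\overline t,\mathbf y\}[F],B[K]\rangle,&-1&<\Re t<0,\\
c(t,\mathbf y)&=\langle\eta,\phi\{u,t,y'\}\Xi\rangle,&|\Im t|&<u.
\end{align*}
By proposition \ref{prop:energy}, these functions are continuous, and holomorphic in $t$ on the stated strips. For $c$ we also use $|P_{1}|\leq H$.

For real $t$ we have $\rho^{-1}(t,-u,y')=(u,t,y')$. Insert one more field into $K$, respectively into $F$, in \eqref{eq:sideways}, and apply \eqref{eq:insert} to both sides. This shows that $c_{+}=c$ for $t\in(0,1)$ and $c_{-}=c$ for $t\in(-1,0)$. The identities extend to the intersections of the strips. Hence $c_{+}$ and $c_{-}$ have the same boundary values at $t=-is$, $|s|<u$.

Let $f$ be a test function supported in $W_{\mathrm L}\cap\{x_{1}>-r\}$. Integrating $c_{\pm}(\pm\varepsilon-is,\mathbf y)$ against $f(s,\mathbf y)$ gives
\begin{align*}
\langle[F],Be^{-\varepsilon H}\Phi(f)e^{\varepsilon H}[K]\rangle\quad\text{and}\quad\langle e^{-\varepsilon H}\Phi(\overline f)e^{\varepsilon H}[F],B[K]\rangle.
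\end{align*}
Letting $\varepsilon\to0$, we obtain
\begin{align}
\label{eq:weak}
\langle\xi,B\Phi(f)\xi'\rangle=\langle\Phi(\overline f)\xi,B\xi'\rangle
\end{align}
for $\xi=[F]$ and $\xi'=[K]$. By corollary \ref{cor:dense}, these vectors form the image under $e^{-H}$ of a dense subspace of $\cH$, so they are dense in $\cD$. As $r$ is arbitrary, \eqref{eq:weak} holds for all $\xi,\xi'\in\cD$ and all $f\in C^{\infty}_{c}(W_{\mathrm L})$.

It remains to pass from weak to strong commutation, which we do as in \cite{FH81,DSW86}. Small time translates of $f$ are still supported in $W_{\mathrm L}$. So \eqref{eq:weak} also holds for $B_{h}=\int h(s)e^{isH}Be^{-isH}ds$, if $h$ is a test function with sufficiently small support. The operator $B_{h}$ preserves $\cD$ and therefore commutes with $\Phi(f)$ on $\cD$. When $h$ runs through an approximate identity, $B_{h}\to B$ strongly, and we get $B\overline{\Phi(f)}\subset\overline{\Phi(f)}B$. The same applies to $B^{*}=\Pi b^{*}\Pi$.
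\end{proof}

The next lemma leads back from the limit theory to the lattice. It is a form of Arveson's lifting of commutants \cite{Ar69}.

\begin{lemma}
\label{lem:lift}
If a self-adjoint $B\in B(\cH)$ commutes with $\Pi\scrN\Pi$, then there is a self-adjoint $b'\in\scrN'$ with $b'\Omega=B\Omega$ and $B=\Pi b'\Pi$.
\end{lemma}
\begin{proof}
We first show that $\cH\subset\overline{\scrN\Omega}$. Let $X\in\cK$ be orthogonal to $\scrN\Omega$. Then $\lim\tr(b_{N}A_{N}^{2}X_{N}^{*})=0$ for all bounded sequences $b_{N}$, so $XA^{2}\approx0$ by duality. It follows that $\|XA\|^{2}=\|XA^{2}X^{*}\|=0$. Therefore $\langle X,[F]\rangle=\lim\tr((XA)^{*}\wh F)=0$ for $F\in\cP(Q)$, and $X\perp\cH$ by corollary \ref{cor:dense}.

We may assume $0\leq B\leq1$. For positive $b\in\scrN$, the positive operators $B$ and $\Pi b\Pi$ commute. Hence
\begin{align*}
0\leq\langle B\Omega,b\Omega\rangle\leq\langle\Omega,b\Omega\rangle.
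\end{align*}
By the Radon-Nikodym theorem for dominated functionals, there is a positive $b'\in\scrN'$, supported on $\overline{\scrN\Omega}$, with $\langle B\Omega,b\Omega\rangle=\langle b'\Omega,b\Omega\rangle$ for all $b\in\scrN$. Both $B\Omega$ and $b'\Omega$ lie in $\overline{\scrN\Omega}$, so they are equal. Finally, for $b\in\scrN$,
\begin{align*}
\Pi b'b\Omega=\Pi bB\Omega=B\Pi b\Omega.
\end{align*}
Thus $\Pi b'=B\Pi$ on $\overline{\scrN\Omega}$, and in particular on $\cH$.
\end{proof}

\begin{theo}
\label{th:wedge}
For every scaling limit satisfying \eqref{eq:B},
\begin{align}
\label{eq:chain}
\scrM(W_{\mathrm R})\subset\Pi\scrN\Pi\subset\scrM(W_{\mathrm L})'.
\end{align}
The spectrum of $U$ is a Lorentz invariant subset of the closed forward light cone.
\end{theo}
\begin{proof}
By lemma \ref{lem:glue}, the algebra $\scrM(W_{\mathrm L})$ commutes with $\Pi\scrN\Pi$. By lemma \ref{lem:lift}, it is contained in $\Pi\scrN'\Pi$. Conjugation with $J$ gives the first inclusion, and the second is part of lemma \ref{lem:glue}.

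In particular, $\Omega$ is cyclic and separating for $\scrM(W_{\mathrm R})$. Let $\Delta$ be the modular operator. The two groups $U(s(e_{0}\pm e_{1}))$ fix $\Omega$, have positive generators $H\pm P_{1}$, and map $\scrM(W_{\mathrm R})$ into itself for $\pm s\geq0$. Under these conditions, Borchers' theorem \cite{Bo92} states that conjugation with $\Delta^{it}$ multiplies $s$ by $e^{\mp2\pi t}$. The translations along $e_{2},\dots,e_{d-1}$ preserve $\scrM(W_{\mathrm R})$ and $\Omega$, so they commute with $\Delta$. Hence the spectrum of $U$ is invariant under boosts in the direction $e_{1}$, and by symmetry under boosts in every coordinate direction. These generate the connected Lorentz group. Since $H\geq0$, the spectrum lies in the forward cone.
\end{proof}

\subsection{Poincar\'e covariance and duality}
\label{sec:poincare}
We can now prove the main result.

\begin{theo}
\label{th:main}
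Consider a scaling limit satisfying \eqref{eq:B} and \eqref{eq:D}.
\begin{itemize}
\item[(a)] $U$ extends to a continuous positive-energy representation of the orthochronous Poincar\'e group which fixes $\Omega$. The $\Phi^{\alpha}$ are covariant, mutually local scalar fields. They satisfy all Wightman axioms, except possibly uniqueness of the vacuum.
\item[(b)] The net $\scrM$ is Poincar\'e covariant, and $\Omega$ is cyclic for the algebra of each double cone. The algebras of spacelike separated double cones commute.
\item[(c)] $\scrM(W)'=\scrM(W')$ for every wedge $W$ with causal complement $W'$. The modular group $\Delta^{it}$ of $(\scrM(W_{\mathrm R}),\Omega)$ is the group of boosts of rapidity $-2\pi t$ in the direction $e_{1}$.
\item[(d)] $\scrM(W_{\mathrm R})=\Pi\scrN\Pi$. The modular flows of the lattice converge to the boosts, in the sense that $A^{4it}\xi A^{-4it}\approx\Delta^{it}\xi$ for all $\xi\in\cH$ and $t\in\R$.
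\end{itemize}
\end{theo}
\begin{proof}
At time-ordered points, the Schwinger functions equal $\langle\Omega,\Psi\rangle$ with $\Psi$ from \eqref{eq:psi}. By theorem \ref{th:euclid}, they are invariant under $O(d-1)$ and annihilated by $\sum_{i}(x^{i}_{0}\partial_{x^{i}_{j}}-x^{i}_{j}\partial_{x^{i}_{0}})$. Both properties persist under analytic continuation in the times. On the boundary they say that the vacuum expectation values of the $\Phi^{\alpha}$ are invariant under $O(d-1)$ and under boosts, cf.~\cite{OS73}. This defines the Poincar\'e representation on $\cD_{0}$, and the fields transform covariantly there. Since $\cD_{0}$ is a core, the closed fields and the net are covariant.

By \eqref{eq:chain} and covariance, $\scrM(W)$ and $\scrM(W')$ commute for every wedge. Two spacelike separated double cones lie in a pair of wedges $W,W'$, and so (b) holds. Let $f$ and $g$ be supported in $W$ and $W'$. Truncating the polar decomposition of $\overline{\Phi(g)}$ gives $B_{k}\in\scrM(W')$ with $B_{k}\to\Phi(g)$ and $B_{k}^{*}\to\Phi(\overline g)$ on $\cD$. Each $B_{k}$ satisfies \eqref{eq:weak}, so $\Phi(f)$ and $\Phi(g)$ commute on $\cD$. A partition of unity gives locality of the fields. Together with theorem \ref{th:wedge} and section \ref{sec:real}, this proves (a).

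For (c), let $V_{\mathrm R}$ be the closure of the set of vectors $X\Omega$, where $X$ is a hermitian polynomial in the fields in $W_{\mathrm R}$. Define $V_{\mathrm L}$ likewise. The Bisognano-Wichmann theorem for Wightman fields \cite{BW75,BW76} states that $V_{\mathrm R}$ is a standard real subspace with symplectic complement $V_{\mathrm R}'=V_{\mathrm L}$. It also identifies the modular group of $V_{\mathrm R}$ with the boosts in (c), and its modular conjugation with the implementer of $\vartheta_{0}\vartheta_{1}$, which is $J|_{\cH}$.

Put $V=\overline{\scrM(W_{\mathrm R})_{\mathrm{sa}}\Omega}$, so that $V'=\overline{\scrM(W_{\mathrm R})'_{\mathrm{sa}}\Omega}$. The elements of $\scrM(W_{\mathrm R})$ commute with the fields in $W_{\mathrm L}$, whence $V\subset V_{\mathrm L}'=V_{\mathrm R}$. The elements of $\scrM(W_{\mathrm R})'$ commute with the fields in $W_{\mathrm R}$, whence $V'\subset V_{\mathrm R}'$. So $V=V_{\mathrm R}$, and the two subspaces have the same modular objects. Tomita's theorem gives $\scrM(W_{\mathrm R})'=J\scrM(W_{\mathrm R})J=\scrM(W_{\mathrm L})$. Covariance proves (c).

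By (c), both inclusions in \eqref{eq:chain} are equalities. For the last assertion, let $\Delta_{N}^{it}X=A_{N}^{4it}XA_{N}^{-4it}$, and let $C$ be the positive contraction on $\cK$ defined by the sequence $(1+\Delta_{N}^{1/2})^{-1}$. As in \eqref{eq:D1}, we have $C(bA^{2}+A^{2}b)=bA^{2}$ for bounded sequences $b$. By weak continuity,
\begin{align*}
C(b\Omega+Jb^{*}\Omega)=b\Omega,\qquad b\in\scrN.
\end{align*}
For self-adjoint $B\in\scrM(W_{\mathrm R})$, lemma \ref{lem:lift} applied to $JBJ$ provides a self-adjoint $b\in\scrN$ with $b\Omega=B\Omega$. Hence $C(1+\Delta^{1/2})B\Omega=B\Omega$. The vectors $(1+\Delta^{1/2})B\Omega$ are total in $\cH$, so $C$ preserves $\cH$ and equals $(1+\Delta^{1/2})^{-1}$ there. Therefore the sequence $g(\Delta_{N})$ acts on $\cH$ as $g(\Delta)$ for every $g\in C_{c}(0,\infty)$. Applying this to $g$ and to $\lambda^{it}g(\lambda)$ proves (d) for the vectors $g(\Delta)\xi$, which are dense.
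\end{proof}

\section{Yang-Mills theory in higher dimensions}
\label{sec:ym}
In this section, $G$ is a compact Lie group and $\pi$ is a finite-dimensional unitary representation.

\subsection{Wilson's action}
Take any couplings $\beta_{N}\geq0$ and spacings $a_{N}\to0$. Suppose that, for each $N$, the Wilson measures on cubes have a translation-invariant weak limit point $\E^{\infty}_{N}$ as $L\to\infty$. This holds, for example, if the Gibbs state at $\beta_{N}$ is unique. With any real constants $c_{N},c'_{N}$, define the renormalized action density
\begin{align*}
\phi_{N}(x)=c_{N}\sum_{p\ni x}\Re\Tr\pi(U_{p})+c'_{N}.
\end{align*}

\begin{corollary}
\label{cor:wilson}
Assume that there are constants $C$, $p$ and $q<d+6$, and a sequence $\varepsilon_{N}\to0$, such that
\begin{align*}
\Big|\E^{\infty}_{N}\prod_{i=1}^{n}\phi_{N}(x^{i})\Big|\leq\prod_{i=1}^{n}C\delta_{i}^{-p},\qquad|\E^{\infty}_{N}\phi_{N}(x^{1})\phi_{N}(x^{2})|\leq C\delta_{1}^{-q}
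\end{align*}
for all $N$, all $n$ and all sites at mutual distances at least $\varepsilon_{N}$. Then the correlation functions converge along a subsequence, and every such limit has the properties stated in theorems \ref{th:euclid} and \ref{th:main}. If, for some $m>0$, also
\begin{align*}
\big|\E^{\infty}_{N}(\Theta F\cdot\tau_{te_{0}}F)-|\E^{\infty}_{N}F|^{2}\big|\leq e^{-mt}\,\E^{\infty}_{N}(\Theta F\cdot F)
\end{align*}
for all polynomials $F$ in the fields which depend only on cells in $\R^{d}_{+}$ and all $t\in a_{N}\mathbb N$, then the vacuum is unique and the mass gap is at least $m$.
\end{corollary}
\begin{proof}
Regard the correlation functions as step functions. The Banach-Alaoglu theorem and a diagonal argument give a subsequence converging weak-$*$ on all sets $\{\min_{i\neq j}|x^{i}-x^{j}|\geq\delta\}$. Every such limit is translation invariant and obeys \eqref{eq:B} and \eqref{eq:D}. Choose $L_{N}$ with $a_{N}L_{N}>2N$ such that all moments of order at most $N$, at sites $|x|\leq N$, differ by at most $1/N$ from those of $\E^{\infty}_{N}$. The cubes then have the same limit, which is a scaling limit in the sense of definition \ref{def:limit}. The last hypothesis passes to the limit and gives $e^{-tH}-|\Omega\rangle\langle\Omega|\leq e^{-mt}$.
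\end{proof}

Perturbation theory predicts $\Gamma(x)\sim|x|^{-6}$ for $d=3$, and $\Gamma(x)\sim|x|^{-8}$ up to logarithms for $d=4$. The thresholds in \eqref{eq:D} are $|x|^{-9}$ and $|x|^{-10}$. With the predicted singularities, the action density has no restriction to sharp time. By theorem \ref{th:main}(d) and remark \ref{rem:timezero}, its wedge algebra would still be the limit of time-zero lattice algebras.

\subsection{The Kogut-Susskind Hamiltonian}
Now let $G$ be connected, and let all $d\geq2$ directions of the cube be spatial. Consider the Gibbs states, at inverse temperatures $\beta_{N}$, of
\begin{align*}
H^{(N)}=-\lambda_{N}\sum_{e}\Delta_{e}-\lambda'_{N}\sum_{p}\Re\Tr\pi(U_{p}),\qquad\lambda_{N}>0,\ \lambda'_{N}\geq0,
\end{align*}
where $\Delta_{e}$ is a bi-invariant Laplacian. As in \cite{BS19}, these are states on the full field algebra. The sequence $\beta_{N}$ may diverge arbitrarily fast, which covers the ground states.

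Let $O_{N}(x)$ be real continuous functions of the link variables with properties (a) and (b) of definition \ref{def:limit}, for example the renormalized magnetic energy density. Denote by $O_{N}(x,t)$ their insertions at imaginary time $t$. For finitely many real test functions $h_{\alpha}$, put $\phi^{\alpha}_{N}(x)=\int h_{\alpha}(t)O_{N}(x,t)dt$.

\begin{corollary}
\label{cor:KS}
Every scaling limit of the fields $\phi^{\alpha}_{N}$ which satisfies \eqref{eq:D} is invariant under all spatial rotations.
\end{corollary}
\begin{proof}
By the Feynman-Kac formula, the imaginary-time correlation functions are those of a lattice model with the loop group $C(\R/\beta_{N}\mathbb Z,G)$ on the edges. The measure $m$ is the normalized Brownian loop measure for $\lambda_{N}\Delta$. It is inversion invariant because the heat kernel is a symmetric class function. The plaquette weight is
\begin{align*}
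w(U)=\exp\Big(\lambda'_{N}\int_{0}^{\beta_{N}}\Re\Tr\pi(U(t))\,dt\Big).
\end{align*}
This is a continuous class function, and $w(UV^{-1})$ is the exponential of a real positive semidefinite kernel. So definition \ref{def:model} is satisfied, and theorem \ref{th:euclid} applies.
\end{proof}

\section{Conclusion}
\label{sec:con}
For the scaling limits considered here, Poincar\'e covariance and Einstein causality need no separate estimates. What remains of the construction of Yang-Mills theory along these lines is the translation invariance and the bounds assumed in corollary \ref{cor:wilson}, a proof that the limit is non-trivial, and the mass gap. Our methods say nothing about these problems.

Several extensions are open. We use cubes because a torus is not reflection positive for coordinate and diagonal mirrors at once. Limits of periodic states are therefore covered only if they are also limits of cubes. We have not treated fermions or Wilson loops of finite size. For the latter, it seems promising that lemmas \ref{lem:open} and \ref{lem:product} do not use that the observables are pointlike. In the Hamiltonian theory no symmetry exchanges space and time, so Lorentz invariance will need a dynamical argument there. Finally, theorem \ref{th:main}(d) concerns half-spaces. It would be desirable to obtain the algebra of a double cone in the same way from the time-zero lattice algebras of its base.

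\end{document}
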